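# Saturation of passive scalar intermittency in a nonlinear flow with Kolmogorov scaling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a scalar advected by a two-dimensional flow that solves a nonlinear fluid equation, the randomly stirred generalized quasi-geostrophic equation in statistical equilibrium. The velocity is non-intermittent and has any scaling exponent $0<h<1$, including the Kolmogorov value $1/3$. Injection by a mean gradient and by random forcing are both treated. We prove that scalar fluctuations stay bounded and that their increments obey the Obukhov–Corrsin upper bound, up to an arbitrarily small loss in the exponent. Jumps of any prescribed height across a distance $r$ nevertheless have probability at least $cr^Z$, where $Z$ depends on neither the height nor the injection. The scaling exponents therefore saturate. The estimates are uniform in the diffusivity and the ultraviolet cutoff, and the nonlinearity may be arbitrarily strong.

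---

A temperature or concentration field governed by

$$\partial_tT+v\cdot\nabla T=\kappa\Delta T+F \tag{1}$$

in a turbulent flow develops cliffs, thin layers across which it changes by as much as its overall fluctuation. Write $\delta_rT=T(x+r)-T(x)$ and $S_p(r)=\mathbb E|\delta_rT|^p\sim|r|^{\zeta_p}$. If cliffs dominate the strong events, $\zeta_p$ should level off at high order, a possibility that goes back to Kraichnan [1]. Celani, Lanotte, Mazzino and Vergassola [2] observed this saturation numerically, for two types of injection, in a non-intermittent two-dimensional flow with exponent $1/3$. It was later seen in three dimensions [3]. For velocities white in time, phenomenological and instanton arguments support it [4].

Rigorous results are recent. Intermittency has been proved for a specially designed deterministic flow [5]. Anomalous exponents have been obtained for steady scalars in frozen random flows, in a perturbative regime and for a bounded range of orders [6]. Second-order regularity is known for Ornstein–Uhlenbeck velocities [7] and for a kinematic model with sweeping and small Kubo number [8]. In these works the velocity is prescribed. I know of no published proof of saturation when it solves a nonlinear fluid equation, which couples all its scales. Such a proof has two tasks. It must show that typical increments are small, whatever the diffusivity, and that cliffs are only polynomially rare. Both are carried out here.

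The flow belongs to the generalized quasi-geostrophic family [9]. On $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, let $\Lambda=(-\Delta)^{1/2}$, and let $\Pi$ project onto the space $\mathcal H$ of real fields with wavenumbers $0<|k|\le K$. Fix $0<h<1$ and $\nu>0$, put $z=1-h$, and consider

$$dq+\Pi(v\cdot\nabla q)\,dt=-\nu\Lambda^{z}q\,dt+\sqrt{2\nu}\,\Lambda^{z/2}dW,\qquad v=m(\Lambda/K)\nabla^\perp\Lambda^{-2-h}q. \tag{2}$$

Here $W$ is a standard Wiener process in $\mathcal H$. The smooth cutoff $m$ takes values in $[0,1]$, equals $1$ on $[0,1/12]$ and vanishes beyond $1/6$. The value $h=0$ would give the Navier–Stokes nonlinearity.

As for related equations [10], the standard Gaussian measure $\mu$ on $\mathcal H$ is invariant, and we take $q$ stationary with this law. At a fixed time $v$ is then Gaussian, with energy spectrum $k^{-1-2h}$. Small eddies are swept and strained by large ones. The turnover time and the damping time at scale $\ell$ both scale as $\ell^z$, so $1/\nu$ is a Reynolds number common to all scales. For $h=1/3$ these are Kolmogorov's laws.

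The injections are those of Ref. [2]. In the first, $F=0$ and $T=g\cdot x+\theta$, with $g\neq0$ and $\theta$ periodic. In the second, $T=\theta$ is periodic and $F$ is centred Gaussian and independent of $v$, with covariance $\delta(t-t')\sum_kF_k\cos k\cdot(x-x')$. The spectrum $F_k\ge0$ is nonzero, supported on finitely many $k\neq0$, and invariant under quarter turns. In both cases $\theta$ is the zero-mean stationary solution. Let $\eta=\kappa^{1/(1+h)}$ be the diffusive scale, and assume $0<\kappa\le1$ and $K\ge1/\eta$. Constants $c,C$ never depend on $\kappa$, $K$ or $r$.

**Theorem.** *There is $Z<\infty$, depending only on $h$, $\nu$ and $m$, such that the following hold for either injection.*

*(i) For all $p\ge2$, $\epsilon>0$ and $|r|\le1$,*
$$\mathbb E|\theta|^p\le C,\qquad S_p(r)\le C|r|^{1-h-\epsilon}.$$
*For random forcing the exponent is sharp at $p=2$: the average of $S_2$ over $|r|\le\ell$ is at least $c\,\ell^{1-h+\epsilon}$ when $\eta\le\ell\le c$.*

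*(ii) For every height $\Theta>0$ there are $c,C>0$ such that*
$$\mathbb P(\delta_rT>\Theta)\ge c|r|^{Z}\qquad\text{for } C\eta\le|r|\le c .$$

To read off the exponents, take any sequence with $r\to0$ and $|r|/\eta\to\infty$, and let $\zeta_p$ be the lower limit of $\log S_p/\log|r|$. (The upper limit works equally well.) Since all moments are bounded, Hölder's inequality gives $S_{p'}\le CS_p^{1-\epsilon}$ for $p'>p$. Thus $\zeta_p$ is nondecreasing, and

$$\zeta_p\uparrow\zeta_\infty\quad(p\to\infty),\qquad 1-h\le\zeta_\infty\le Z<\infty .$$

In particular, $S_p/S_2^{p/2}$ diverges as a power of $1/|r|$ for every $p>2Z/(1-h)$.

Both parts of the proof use the structure of the generator of (2). Let $e_i$ be the real orthonormal Fourier basis of $\mathcal H$, with wavevectors $k_i$. Write $q=\sum q_ie_i$, $v=\sum q_i\sigma_i$, $\gamma_i=\nu|k_i|^z$ and $Df=\sum(\partial_if)e_i$, where $\partial_i=\partial/\partial q_i$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\mathbb T^2)$. The generator is $\mathcal S+\mathcal A$, where

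$$\mathcal S=\sum_i\gamma_i(\partial_i^2-q_i\partial_i),\qquad \mathcal Af=\langle q,w\cdot\nabla Df\rangle,\qquad w=v .$$

The field $q(X_t+\cdot)$ seen from a fluid particle $X_t$ is also Markov. Its generator has the same form with $w=v-v(0)$, because translations commute with $\Pi$ and preserve the law of the noise. For both choices of $w$,

$$\int f\,\mathcal Af'\,d\mu=\int\langle Df,\,w\cdot\nabla Df'\rangle\,d\mu . \tag{3}$$

Indeed, $J_{ij}=\langle e_i,w\cdot\nabla e_j\rangle$ is antisymmetric. Moreover $\sum_i\partial_iJ_{ij}=\int\mathbb E_\mu[q(x)w(x)]\cdot\nabla e_j\,dx=0$, since $\mathbb E_\mu[q(x)v(x)]$ is constant and $\mathbb E_\mu[q(x)v(0)]$ is a skew gradient. Gaussian integration by parts now gives (3). Hence $\mathcal A$ is antisymmetric and $\mu$ is invariant in both frames.

The nonlinearity conserves $\|q\|$. Solutions are therefore global, and their derivatives with respect to the initial datum have moments growing at most exponentially in $\|q_0\|$. This justifies, at fixed $K$, the integrations by parts below. We also use that $\|v\|_{C^{h-\epsilon}}$ has all moments bounded uniformly in $K$, and the Sobolev inequality

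$$\|\Lambda^{-z/2}\Pi f\|\le C\|f\|_{L^\varpi},\qquad 2/\varpi=1+z/2 . \tag{4}$$

We begin with the low orders. Let $U_{s,t}$ be the solution operator of (1) with $F=0$. It is a Markov operator and contracts every $L^p$. Put

$$\|f\|_N^2=\sum_k\min(1,|k|^2/N^2)\,|\hat f_k|^2,$$

with Parseval's normalization. This is comparable to the average of $\|\delta_rf\|^2$ over $|r|\le1/N$, and $\|\delta_rf\|\le C(1+N|r|)\|f\|_N$.

**Lemma 1.** *Let $\vartheta_0$ have zero mean and be measurable with respect to the past at time $0$. Suppose $\|\vartheta_0\|\le1$ and $\mathbb E\|\vartheta_0\|^2\le\delta\le1$, and set $\vartheta_s=U_{0,s}\vartheta_0$. For $t,N\ge1$ and $\epsilon>0$,*

$$\int_0^t\mathbb E\|\vartheta_s\|_N^2\,ds\le C_\epsilon\,(Nt/\delta)^\epsilon\,\delta N^{-z}. \tag{5}$$

*Proof.* Replace the scalar equation by its Galerkin truncation at a level $K'\ge K$. The bound will not depend on $K'$, and it passes to the limit by lower semicontinuity. We may take $N$ dyadic and $\epsilon$ small.

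*Step 1: an entropy inequality.* The matrix $R_s(q)=\mathbb E[\vartheta_s\otimes\vartheta_s\mid q_s=q]$ is nonnegative, has trace at most $1$, and solves

$$\partial_sR=(\mathcal S-\mathcal A)R+[R,\mathsf V]+\kappa(\Delta R+R\Delta),$$

where $\mathsf V$ is the antisymmetric matrix of $v\cdot\nabla$. All quantities to be estimated are linear in $R$, so by approximation we may assume $R_0$ smooth.

For $\lambda>0$, let $\phi(0)=0$ and $\phi'(x)=\log(1+x/\lambda)$. Differentiate $\mathbb E\operatorname{tr}\phi(R)$ in time. The terms containing $\mathcal A$ and $\mathsf V$ vanish. The diffusive term is nonpositive, since $R\phi'(R)\ge0$. In an eigenbasis of $R+\lambda$, with eigenvalues $\rho_a$, the term containing $\mathcal S$ equals

$$-\mathbb E\sum_{i,a,b}\gamma_i|(\partial_iR)_{ab}|^2\,\frac{\log\rho_a-\log\rho_b}{\rho_a-\rho_b}\le-\mathcal I,\qquad \mathcal I:=\mathbb E\sum_{i,a,b}\gamma_i\frac{2|(\partial_iR)_{ab}|^2}{\rho_a+\rho_b}.$$

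Since $0\le\phi(x)\le x\phi'(x)$, it follows that

$$\int_0^t\mathcal I\,ds\le\delta\log(1+1/\lambda). \tag{6}$$

The quantity $\mathcal I$ is a quantum Fisher information [11]. For matrices $B_i(q)$, Gaussian integration by parts gives

$$\mathbb E\sum_iq_i\langle\vartheta,B_i\vartheta\rangle=\mathbb E\sum_i\langle\vartheta,(\partial_iB_i)\vartheta\rangle+\mathbb E\sum_i\operatorname{tr}(B_i\,\partial_iR). \tag{7}$$

By Cauchy–Schwarz in the eigenbasis, the last term is bounded in modulus by

$$\mathcal I^{1/2}\Big(\mathbb E\sum_i\gamma_i^{-1}\big(\|B_i\vartheta\|^2+\|B_i^*\vartheta\|^2+2\lambda\|B_i\|_{\rm HS}^2\big)\Big)^{1/2}. \tag{8}$$

*Step 2: a flux observable.* The observable below plays the role of the first corrector in the perturbed test function method used in Ref. [7]. Let $b\ge32$ be a dyadic constant, to be fixed later. Put $M=bN$ and suppose for now that $N\le1/(48b\eta)$.

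Choose a smooth $0\le\chi\le1$, supported in $[1/2,4]$ and equal to $1$ on $[1,2]$. Set $P=\chi(\Lambda/N)$ and $u=\chi(\Lambda/M)v$. Let $H$ be a smooth filter at scale $M$, equal to $1$ for $M/4\le|k|\le8M$ and supported in $M/8\le|k|\le16M$. Define

$$\Phi=\int\vartheta\,u\cdot\nabla P\vartheta\,dx=\int(H\vartheta)\,u\cdot\nabla P\vartheta\,dx .$$

Apply the material derivative to each of the three factors. The drift of $\Phi$ is a diffusive term $\Phi_\kappa$ plus

$$\begin{aligned}\Phi'={}&\int(H\vartheta)\,\mathcal Su\cdot\nabla P\vartheta+\int([v\cdot\nabla,H]\vartheta)\,u\cdot\nabla P\vartheta\\&+\int(H\vartheta)\,u\cdot[v\cdot\nabla,\nabla P]\vartheta+\int(H\vartheta)\,(\mathcal Au+v\cdot\nabla u)\cdot\nabla P\vartheta .\end{aligned}$$

Each term has the form $\sum_iq_i\langle\vartheta,B_i\vartheta\rangle$, with $B_i$ constant or linear in $q$. In the first three terms, $q_i$ is taken from $u$. In the fourth, if $G$ is the convolution kernel that produces $u$ from $q$,

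$$(\mathcal Au+v\cdot\nabla u)(x)=\sum_iq_i\big\langle e_i,\,(v(\cdot)-v(x))\cdot\nabla[G(x-\cdot)]\big\rangle . \tag{9}$$

Only a velocity difference appears here, which expresses the cancellation of sweeping.

*Step 3: the mean part.* The first term on the right of (7) is the expectation of $\bar\Phi$, the $\mu$-average of $\Phi'$ at frozen $\vartheta$. Both $\mathcal S\Phi$ and $\mathcal A\Phi$ average to zero. Only the motion $\dot\vartheta=-v\cdot\nabla\vartheta$ contributes, and

$$\bar\Phi=\sum_i\chi(|k_i|/M)\Big(\|P^{1/2}(\sigma_i\cdot\nabla\vartheta)\|^2-\langle\sigma_i\cdot\nabla\vartheta,\sigma_i\cdot\nabla P\vartheta\rangle\Big).$$

Since $4M\le K/12$, the cutoff $m$ equals $1$ on these modes. By lattice symmetry, $\sum_i\chi\,\sigma_i\otimes\sigma_i$ is a constant multiple of the identity, of order $M^{-2h}$. Also,

$$\|P^{1/2}\nabla\cdot(\sigma_i\vartheta)\|^2\le CN^2M^{-2-2h}\sum_{|k|\le4N}\sum_\pm|\hat\vartheta_{k\pm k_i}|^2,$$

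and summing over $i$ counts each Fourier coefficient at most $CN^2$ times. Denoting spectral bands by subscripts, we obtain

$$\bar\Phi\le-c\,b^{-2h}N^{2z}\Big(\|\vartheta_{[N,2N)}\|^2-C_1b^{-2}\|\vartheta_{[M/4,8M)}\|^2\Big), \tag{10}$$

with $C_1$ independent of $b$. Fix $b$ so that $5C_1b^{-2}\le1/2$.

*Step 4: the fluctuating part.* Let $L=1+N^\epsilon\|v\|_{C^{h-\epsilon}}$. Then $|v(x)-v(y)|\le LN^{-h}(1+N|x-y|)$ and $\|u\|_\infty\le CLN^{-h}$. Each of the operators

$$H,\qquad N^{-1}\nabla P,\qquad (LN^{z})^{-1}[v\cdot\nabla,H],\qquad (LN^{1+z})^{-1}[v\cdot\nabla,\nabla P]$$

annihilates constants and has a kernel bounded by $CN^2(1+N|x-y|)^{-5}$. For the commutators, this holds because the kernel is $v(x)-v(y)$ times the gradient of the filter kernel. Any such operator $O$ satisfies

$$\|Of\|\le C\|f\|_N,\qquad\|O\|_{\rm op}\le C,\qquad\|O\|_{\rm HS}\le CN .$$

In every term of $\Phi'$ we can write $B_i=O^*\mathcal Y_iO'$, where $O,O'$ are of this type and $\mathcal Y_i$ is a multiplication operator with

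$$\sup_x\sum_i\gamma_i^{-1}|\mathcal Y_i(x)|^2\le CL^2N^{3z}. \tag{11}$$

In the first three terms, $|\mathcal Y_i|\le CLN^{1+z}|\sigma_i|$ for $|k_i|\asymp N$ and $\mathcal Y_i=0$ otherwise. Then (11) follows from $\sum_{|k_i|\asymp N}|\sigma_i|^2\le CN^{-2h}$. In the fourth term, $\mathcal Y_i$ is $N$ times the coefficient in (9). We have $|\nabla G(y)|\le CN^{2-h}(1+N|y|)^{-6}$, so

$$N\big\|(v-v(x))\cdot\nabla G(x-\cdot)\big\|_{L^\varpi}\le CLN^{3-2h-2/\varpi}=CLN^{3z/2},$$

and (4) gives (11). Consequently (8) is at most

$$CN^{3z/2}\,\mathcal I^{1/2}\big(\mathbb E[L^2(\|\vartheta\|_N^2+\lambda N^2)]\big)^{1/2}. \tag{12}$$

The remaining terms obey

$$|\Phi|\le CLN^z\|\vartheta\|^2,\qquad |\Phi_\kappa|\le CN^{3z/2}\big(\kappa\|\nabla\vartheta\|^2\big)^{1/2}L\|\vartheta\|_N ,$$

where we used $\kappa N^2\le N^z$. The energy inequality gives $\kappa\int_0^t\mathbb E\|\nabla\vartheta\|^2ds\le\delta$.

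*Step 5: closing the estimate.* Put $\mathcal N=Nt/\delta$ and $\lambda=\mathcal N^{-10}$. The moment bounds on $v$ imply, for any random $0\le\Xi\le1$ and $j=1,2$,

$$\mathbb E[L^j\Xi]\le\mathcal N^{2j\epsilon}\,\mathbb E\Xi+C\mathcal N^{-10}.$$

Let $E_N=\int_0^t\mathbb E\|\vartheta_{[N,2N)}\|^2ds$, and let $\Sigma_N$ be the left side of (5). Integrate the drift of $\Phi$ over $[0,t]$ and use (6), (10) and (12). The result is

$$E_N\le C_1b^{-2}\sum_{M/4\le N'\le4M}E_{N'}+C\mathcal N^{3\epsilon}\Big(\delta N^{-z}+\sqrt{\delta N^{-z}\Sigma_N}\Big),$$

with $N'$ dyadic. This also holds for $N>1/(48b\eta)$, because then $E_N\le\delta/(\kappa N^2)\le C\delta N^{-z}$.

The number $\mathcal X=\sup_N\mathcal N^{-6\epsilon}N^zE_N/\delta$ is finite by the energy inequality. If $6\epsilon<z$, summing over shells gives $\Sigma_N\le C\mathcal X\mathcal N^{6\epsilon}\delta N^{-z}$. Hence $\mathcal X\le\mathcal X/2+C+C\sqrt{\mathcal X}$, so $\mathcal X\le C$. Renaming $\epsilon$ proves (5). ∎

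Part (i) of the theorem follows. Since $\|\vartheta_s\|$ decreases, (5) with $N=1$ gives $\mathbb E\|\vartheta_t\|^2\le C(\delta/t)^{1-\epsilon}$. Applying this on $j$ successive intervals yields decay with the power $\sum_{i=1}^j(1-\epsilon)^i$, which can be made arbitrarily large. Thus

$$\mathbb E\|\vartheta_t\|^2\le C_n(1+t)^{-n}\quad\text{for every }n. \tag{13}$$

For the mean gradient, $\theta=-\int_0^\infty U_{-t,0}(g\cdot v_{-t})\,dt$. For random forcing, $\theta$ is Gaussian given $v$, with covariance $\sum_a\int_0^\infty U_{-t,0}f_a\otimes U_{-t,0}f_a\,dt$, where the $f_a$ are finitely many sines and cosines.

In both cases the injected function $f$ has all moments of $\|f\|_\infty$ bounded. Apply (5) and (13) to $f/\|f\|$, discarding the event $\|f\|>N^\epsilon$ in (5) and using Cauchy–Schwarz in (13). Together with $|U f|\le\|f\|_\infty$, (13) shows that $\mathbb E\|U_{-t,0}f\|_{L^p}^p$ decays faster than any power. Minkowski's inequality and homogeneity then give $\mathbb E|\theta|^p\le C$.

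Next take $N=1/|r|$ and split the time integrals at $t=N^\epsilon$. Use (5) before this time, with Cauchy–Schwarz in time for the mean gradient, and use (13) after it. This gives $\mathbb E\|\theta\|_N^2\le CN^{-z+C\epsilon}$, which is the bound on $S_2$. Hölder's inequality extends it to all $p\ge2$.

For sharpness, let $P_0$ be a smooth low-pass filter at scale $N\le1/\eta$, equal to $1$ on the forced modes. In the steady state, the fixed positive input of variance equals

$$\kappa\,\mathbb E\|\nabla P_0\theta\|^2-\mathbb E\langle\nabla P_0\theta,\,P_0(v\theta)-P_0v\,P_0\theta\rangle .$$

With $p_0$ the kernel of $P_0$, the identity of Constantin, E and Titi [12] reads

$$P_0(v\theta)-P_0v\,P_0\theta=\int p_0(y)\,\delta_yv\,\delta_y\theta\,dy-(v-P_0v)(\theta-P_0\theta).$$

Its norm is at most $CLN^{-h}\|\theta\|_N$. Therefore

$$c\le N^z\,\mathbb E[L\|\theta\|_N^2]\le CN^{z+\epsilon}\big(\mathbb E\|\theta\|_N^2\big)^{1-\epsilon},$$

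which completes the proof of (i). The mean gradient will require one more consequence of Lemma 1.

**Lemma 2.** *For injection by a mean gradient, there is $\Theta_0$, independent of $\kappa$ and $K$, such that $\mathbb P(\|\theta\|_\infty\le\Theta_0)\ge9/10$.*

*Proof.* We use Moser's iteration. Let $f$ be measurable with respect to the past, with $\|f\|=1$. After subtracting its mean, (5) gives $\int_0^1\mathbb E\|U_{0,s}f\|^2_{H^{z/4}}ds\le C$. Sobolev's inequality and the monotonicity of $L^p$ norms imply $\mathbb E\|U_{0,s}f\|_{L^{2\alpha}}^2\le C/s$ for $s\le1$, where $\alpha=(1-z/4)^{-1}>1$.

Take $f$ proportional to $|\vartheta|^{p/2}$ and use Jensen's inequality $|U\vartheta|^{p/2}\le U|\vartheta|^{p/2}$. We get

$$\mathbb E\big(\|U_{0,s}\vartheta\|_{L^{\alpha p}}/\|\vartheta\|_{L^p}\big)^p\le C/s\qquad(p\ge2).$$

Apply this on consecutive intervals of length $2^{-n-1}$, with $p=2\alpha^n$. The expectation of $\log^+$ of the $n$th ratio is at most $C(n+1)\alpha^{-n}$, which is summable. Thus $\mathbb E\log^+(\|U_{0,1}\vartheta\|_\infty/\|\vartheta\|)\le C$. Finally,

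$$\|\theta_1\|_\infty\le\|U_{0,1}\theta_0\|_\infty+\int_0^1\|g\cdot v\|_\infty\,dt,$$

and $\mathbb E\|\theta_0\|^2\le C$. ∎

We now turn to the cliffs, whose Lagrangian origin was described in Ref. [2]: a persistent flow brings together fluid from distant places. We shall exhibit such an event and show that each halving of the distance reduces its probability by a bounded factor.

From now on, $q$ is seen from a fluid particle $X_t$ and $w=v-v(0)$. Start $X_0$ uniformly on the torus, independently of everything else. By incompressibility, $X_t$ remains uniform given the flow and the forcing. The scalar increment at $X_t$ therefore has the law of $\delta_rT$.

The event will confine $q_t$ to a moving box. Its probability is estimated by comparison with a family of trial fields, defined as follows.

Use the periodized Meyer wavelets $\psi_I$ [13]. Together with the constants, they form an orthonormal basis of $L^2(\mathbb T^2)$. They have dyadic scales $\ell_I\le1$, centres $x_I$ on grids of mesh $2\pi\ell_I$, and spectra in $1/3\le|k|\ell_I\le2$. Retain those with $1/\ell_I\le K/2$. These belong to $\mathcal H$, and the others generate no velocity. If $\sigma_I$ is the velocity generated by $\psi_I$, then for $n=0,1$,

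$$\ell_I^{1+n}|\nabla^n\psi_I(x)|+\ell_I^{n-h}|\nabla^n\sigma_I(x)|\le C(1+|x-x_I|/\ell_I)^{-10}. \tag{14}$$

For a working scale $\ell\le1$, put

$$d_I=\frac{\ell}{\ell_I}+\frac{\ell_I}{\ell}+\frac{|x_I|}{\ell},\qquad a_I=a\,d_I^{\,\epsilon_0},\qquad\epsilon_0=\tfrac12\min(h,z).$$

At most $Cd^4$ wavelets have $d_I\le d$. We can thus fix $a\ge1$ so that, for standard normal variables $s_I$ and every $\ell$,

$$\sum_I\mathbb P(|s_I|>a_I/2)\le1/10. \tag{15}$$

If $\xi\in\mathcal H$ satisfies $|\langle\xi,\psi_I\rangle|\le a_I$ for all retained $I$, its velocity obeys

$$|v_\xi(x)-v_\xi(0)|\le C_0\,\ell^h(1+|x|/\ell)^{h+\epsilon_0}, \tag{16}$$

where we may take $C_0\ge1$. To see this, let $\bar\ell=\ell+|x|$. By (14), a level $\ell_I=s\le\bar\ell$ contributes at most $Cs^h(\ell/s+\bar\ell/\ell)^{\epsilon_0}$. By the gradient bound, a level $s>\bar\ell$ contributes at most $C\bar\ell s^{h-1}(s/\ell)^{\epsilon_0}$. Both series are geometric, and they sum to at most $C\bar\ell^h(\bar\ell/\ell)^{\epsilon_0}$.

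Set $A=240C_0$, $t_1=1/(2A)$ and $\hat r=r/|r|$. We prescribe a path $y(t)\in\mathbb R^2$ and a scale $\ell(t)$ in two stages.

- *Preparation*, $0\le t\le t_1$. Here $\ell=1$. The path is smooth and stays at distance at least $1$ from $2\pi\mathbb Z^2$. It starts at rest from a point $y_0$, to be chosen later, and reaches $\hat r$ with velocity $-A\hat r$. Its derivatives can be bounded uniformly in $\hat r$.
- *Compression*, $t_1\le t\le\tau$. Here $y=\ell\hat r$ and $\dot\ell=-A\ell^h$. The stage ends when $\ell=|r|$.

Take the stream function of the uniform flow $\dot y$ that vanishes at $y$. Multiply it by a fixed smooth radial function of $(x-y)/\ell$, equal to $1$ for $|x-y|\le\ell/4$ and to $0$ for $|x-y|\ge\ell/2$. Call the periodized result $\Psi_t$, and set $\bar q_t=m(\Lambda/K)\Lambda^{2+h}\Psi_t$. The velocity $\bar v$ of $\bar q_t$ satisfies

$$\|\bar v-\nabla^\perp\Psi_t\|_\infty\le C|\dot y|/(K\ell). \tag{17}$$

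The moving box is

$$\mathcal G_t=\{q:\ |\langle q-\bar q_t,\psi_I\rangle|\le a_I(t)\text{ for all retained }I\}.$$

**Lemma 3.** *Let $\mathcal P(q)$ be the probability that $q_t\in\mathcal G_t$ for all $t\le\tau$, given $q_0=q$. If $K|r|\ge1$, then*

$$\mu\{q:\mathcal P(q)\ge c|r|^Z\}\ge2/5 .$$

*Here $c$ may depend on the preparation, while $Z$ depends only on $h$, $\nu$ and $m$.*

*Proof.* Fix a smooth odd diffeomorphism $\omega:\mathbb R\to(-1,1)$ with $\omega(s)=s$ for $|s|\le1/2$ and $\omega(s)=1-1/s$ for large $s$. Draw one sample from $\mu$. Replace each retained wavelet coefficient $s_I$ by $\xi_I=a_I\omega(s_I/a_I)$, and add $\bar q_t$. This defines a trial field $Q_t\in\mathcal G_t$.

The law of $Q_t$ has a smooth density $\rho_t$ with respect to $\mu$, and at the point $Q_t$,

$$D\log\rho_t=\bar q_t+\sum_I\beta_I\psi_I,\qquad\beta_I=\xi_I-\frac{s_I}{\omega'}-\frac{\omega''}{a_I\omega'^2}.$$

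The derivatives of $\omega$ are evaluated at $s_I/a_I$. Both $\beta_I$ and $\dot\xi_I$ vanish unless $|s_I|>a_I/2$. Moreover, $\beta_I$ is bounded by a fixed polynomial in $s_I$, and $|\dot\xi_I|\le C|\dot a_I|\le Ca_I|\dot\ell|/\ell$. Hence, for every $n$,

$$(\mathbb E\beta_I^2)^{1/2}\le C_nd_I^{-n},\qquad(\mathbb E\dot\xi_I^2)^{1/2}\le C_n\ell^{-z}d_I^{-n}. \tag{18}$$

We adapt Nash's logarithmic estimate, in the form that allows an antisymmetric coefficient matrix [14]. By (3), $J$ is such a matrix on the space of fields. Let $V_t(q)\ge0$ be continuous in $t$, smooth in $q$ with bounded derivatives, bounded, and zero exactly on $\mathcal G_t$. Define

$$f_t(q)=\log\mathbb E\Big[\exp\Big(-j\int_t^\tau V_s(q_s)\,ds\Big)\,\Big|\,q_t=q\Big].$$

By the Feynman–Kac formula,

$$\partial_tf=-(\mathcal S+\mathcal A)f-\nu\|\Lambda^{z/2}Df\|^2+jV .$$

Since $V_t(Q_t)=0$, integration by parts and (3) give

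$$\frac d{dt}\mathbb Ef_t(Q_t)=\mathbb E\big[-\nu\|\Lambda^{z/2}Df\|^2+\langle Df,\Gamma_t\rangle\big]\le\frac1{4\nu}\mathbb E\|\Lambda^{-z/2}\Gamma_t\|^2,$$

where

$$\Gamma_t=\nu\Lambda^zD\log\rho_t+\Pi(w\cdot\nabla D\log\rho_t)+\dot Q_t .$$

Integrate in time, use $f_\tau=0$, and let $j\to\infty$. Continuity of paths and monotone convergence yield

$$\mathbb E\log\mathcal P(Q_0)\ge-\frac1{4\nu}\int_0^\tau\mathbb E\|\Lambda^{-z/2}\Gamma_t\|^2\,dt. \tag{19}$$

It remains to bound the integrand. During compression, (16) and (17) give $|w(x)|\le C\ell^h(1+|x|/\ell)$ on $\mathcal G_t$. By (14),

$$\|\Lambda^{z/2}\psi_I\|+\ell^{-z}\|\Lambda^{-z/2}\psi_I\|\le Cd_I\ell^{-z/2},$$

$$\|w\cdot\nabla\psi_I\|_{L^\varpi}\le C\ell^hd_I\,\ell_I^{-1+z/2}\le Cd_I^2\ell^{-z/2}.$$

These terms are summable against (18).

In this stage $\Psi_t$ is the periodization of $A\ell^{1+h}$ times a fixed test function of $x/\ell$. On the plane, $\Lambda^{2+h}$ of a test function decays like $|x|^{-4-h}$. Since $K\ell\ge1$, it follows that

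$$|\bar q|+\ell|\nabla\bar q|+\ell^z|\partial_t\bar q|\le C\ell^{-1}(1+|x|/\ell)^{-3}.$$

Therefore $\|\Lambda^{z/2}\bar q\|$, $\|w\cdot\nabla\bar q\|_{L^\varpi}$ and $\|\partial_t\bar q\|_{L^\varpi}$ are also at most $C\ell^{-z/2}$. Minkowski's inequality and (4) now give

$$\mathbb E\|\Lambda^{-z/2}\Gamma_t\|^2\le C(1+\nu)^2\ell^{-z}.$$

The same estimates with $\ell=1$ bound the contribution of the preparation by a constant. During compression, $\ell^{-z}dt=-d\ell/(A\ell)$. So the right side of (19) is at least $-\mathcal C$, where

$$\mathcal C=C+\tfrac Z2\log(1/|r|),\qquad Z=C(h,m)(\nu+\nu^{-1}).$$

Since $\log\mathcal P\le0$, Markov's inequality gives $\mathcal P(Q_0)\ge e^{-2\mathcal C}$ with probability at least $1/2$. Finally $\bar q_0=0$, so by (15) the field $Q_0$ equals the original $\mu$-sample with probability at least $9/10$. ∎

We show that confinement to the boxes produces a cliff. Assume $q_t\in\mathcal G_t$ on $[0,\tau]$, and write $y^0=0$, $y^1=y$. In the moving frame, consider the backward trajectories

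$$Y^j_s=y^j(\tau)-\int_s^\tau w(t,Y^j_t)\,dt+\sqrt{2\kappa}\,\mathbf B_{\tau-s},\qquad j=0,1,$$

driven by a common, independent Brownian motion $\mathbf B$. They end at $0$ and $r$. The stochastic representation of (1) expresses the scalar at these two points through averages over $\mathbf B$.

We have $\tau-s\le C\ell(s)^z$. Apply Doob's inequality at each dyadic value of $\ell$ and sum. Except on an event of probability

$$\varepsilon_B\le C(\eta/|r|)^{1+h},$$

the Brownian displacement is at most $\ell(s)/40$ for all $s$. Outside that event we claim

$$|Y^j_s-y^j(s)|\le\ell(s)/10\qquad(0\le s\le\tau,\ j=0,1). \tag{20}$$

As long as (20) holds, going backward from $\tau$, we have $\nabla^\perp\Psi(Y^j)=\dot y^j$. Also $\nabla^\perp\Psi(0)=0$. During compression, (16) and (17) then give

$$|w(Y^j)-\dot y^j|\le3C_0\ell^h+CA\ell^h/(K\ell)\le|\dot\ell|/40,$$

provided $|r|/\eta$, and hence $K|r|$, is large enough. During preparation, the integral of this error is at most $6C_0t_1+CK^{-1}\int|\dot y|\,dt\le1/40$ for large $K$. The total deviation is thus at most $3\ell(s)/40$. By continuity, (20) never fails.

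For the mean gradient, the increment at time $\tau$ is

$$\delta_rT=\mathbb E_{\mathbf B}\big[g\cdot(Y_0^1-Y_0^0)+\theta_0(X_0+Y_0^1)-\theta_0(X_0+Y_0^0)\big].$$

Choose $y_0$ with $g\cdot y_0\ge\Theta+2\Theta_0+|g|$. Even on the exceptional Brownian event,

$$|Y_0^1-Y_0^0|\le1+2\int_0^\tau\|w\|_\infty\,dt\le C .$$

Here the Brownian terms cancel, and (16) bounds the contribution of the compression by $C\int_0^1\ell^{-h-\epsilon_0}d\ell<\infty$. Hence, if $\|\theta_0\|_\infty\le\Theta_0$,

$$\delta_rT\ge g\cdot y_0-|g|/5-C\varepsilon_B-2\Theta_0>\Theta$$

once $|r|/\eta$ is large enough. By Lemmas 2 and 3, the conditions $\|\theta_0\|_\infty\le\Theta_0$ and $\mathcal P(q_0)\ge c|r|^Z$ hold together with probability at least $3/10$. The Markov property proves (ii) for this injection.

For random forcing, any fixed $y_0$ will do. Quarter-turn symmetry provides a forced mode with $|k\cdot\hat r|\ge|k|/\sqrt2$. Given the flow and the particle, the increment is a centred Gaussian variable with variance at least

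$$F_k\int_0^\tau\big|\mathbb E_{\mathbf B}\big(e^{ik\cdot Y^1_s}-e^{ik\cdot Y^0_s}\big)\big|^2ds .$$

If $|r|\le1/(2|k|)$, the compression contains an interval of fixed length on which $1/2\le|k|\ell\le1$. On that interval, (20) bounds the modulus below by

$$2\sin\frac{|k|\ell}{2\sqrt2}-\frac{|k|\ell}5-4\varepsilon_B\ge\frac15,$$

provided $\varepsilon_B\le1/100$. The conditional variance is therefore bounded below, and the increment exceeds $\Theta$ with conditional probability at least a positive constant. Lemma 3 completes the proof of the theorem. ∎

Saturation thus holds in a flow with Kolmogorov scaling whose eddies advect one another, at every value of the Reynolds number $1/\nu$. The same compression serves for every height and for both injections. Those choices affect only the preparation and the constants, which is why $Z$ does not depend on them.

Some of the observations in Ref. [2] remain outside this result. The flow (2) is an equilibrium ensemble, and the proof uses its explicit invariant measure, so the Navier–Stokes inverse cascade is not covered. The number $Z$ is a common upper bound on $\zeta_\infty$ for the two injections, and equality of their high-order exponents is not proved. The theorem also does not decide whether $\zeta_\infty$ is reached at a finite order, and it does not address the anisotropy of odd-order moments.

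---

[1] R. H. Kraichnan, Phys. Rev. Lett. **72**, 1016 (1994).

[2] A. Celani, A. Lanotte, A. Mazzino and M. Vergassola, *Universality and saturation of intermittency in passive scalar turbulence*, arXiv:chao-dyn/9909038; *Fronts in passive scalar turbulence*, arXiv:nlin/0009014.

[3] K. P. Iyer, J. Schumacher, K. R. Sreenivasan and P. K. Yeung, arXiv:1807.01651.

[4] V. Yakhot, Phys. Rev. E **55**, 329 (1997); M. Chertkov, Phys. Rev. E **55**, 2722 (1997); E. Balkovsky and V. Lebedev, Phys. Rev. E **58**, 5776 (1998).

[5] E. Hess-Childs and K. Rowan, arXiv:2508.00115.

[6] S. Armstrong and S. Zahedi, arXiv:2612.50939.

[7] E. Luongo and U. Pappalettera, arXiv:2612.40727.

[8] C. De Lellis, arXiv:2611.07076; C. Fefferman and S. Mayboroda, arXiv:2611.07694.

[9] R. T. Pierrehumbert, I. M. Held and K. L. Swanson, Chaos Solitons Fractals **4**, 1111 (1994).

[10] S. Albeverio and A. B. Cruzeiro, Commun. Math. Phys. **129**, 431 (1990); D. Luo and R. Zhu, arXiv:2004.06927.

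[11] S. L. Braunstein and C. M. Caves, Phys. Rev. Lett. **72**, 3439 (1994).

[12] P. Constantin, W. E and E. S. Titi, Commun. Math. Phys. **165**, 207 (1994).

[13] Y. Meyer, *Wavelets and Operators* (Cambridge University Press, 1992), Chap. 3.

[14] J. Nash, Amer. J. Math. **80**, 931 (1958); H. Osada, J. Math. Kyoto Univ. **27**, 597 (1987). Inequality (19) is also a lower bound of the type introduced by M. D. Donsker and S. R. S. Varadhan, Commun. Pure Appl. Math. **28**, 1 (1975).
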